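\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{corol}[theor]{Corollary}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Irreducible representations from character varieties]{Irreducible representations of mapping class groups from $\SU(N)$-character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a closed oriented surface of genus at least $3$ and any $N\geq 3$, we decompose the unitary representation of the mapping class group on the $L^2$-space of the $\SU(N)$-character variety. Apart from the constants, it has two irreducible constituents for each divisor of $N$. This solves a problem of W. Goldman for these groups and surfaces. Our main tool is a sequence of mapping classes which tends to the identity near the trivial representation, at a rate controlled by a Lie--Poisson bracket.
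\end{abstract}

\maketitle

\section{Introduction}

The character variety $X=\Hom(\pi_1\Sigma,G)/G$ of a closed oriented surface $\Sigma$ in a compact Lie group $G$ carries the symplectic structure of Atiyah--Bott and Goldman \cite{AB,Go1}. The mapping class group $\Gamma$ of $\Sigma$ preserves the associated finite measure, and so acts unitarily on $\HH=L^2(X)$. W. Goldman \cite{Go3} proved that the action is ergodic for $G=\SU(2)$. D. Pickrell and E. Xia \cite{PX} extended this to all compact connected $G$, one component of $X$ at a time. The action is even weakly mixing, so for $G=\SU(N)$ the constants are the only finite-dimensional subrepresentation of $\HH$. Subgroups of $\Gamma$ were studied in \cite{FuM,Bo,MW}; see also the survey \cite{CMS}. Much less is known about the orthogonal complement $\HH_0$ of the constants. Goldman \cite{Go5} showed that it is reducible for $G=\SU(N)$. He asked for its decomposition into irreducible representations and for a geometric description of the constituents \cite[Problems 2.4 and 2.5]{Go4}. His model was the case of $G=\operatorname{U}(1)$ on the torus, where there are infinitely many constituents.

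In this paper we solve both problems for $G=\SU(N)$ with $N\geq 3$ and $\Sigma$ of genus $g\geq 3$. More precisely, for a positive divisor $m$ of $N$, consider the functions
$$
\rho\longmapsto \operatorname{Re}\tr\rho(c^m)\qquad\text{and}\qquad \rho\longmapsto \operatorname{Im}\tr\rho(c^m),
$$
where $c$ runs over the nonseparating simple closed curves. Subtract their mean values, and let $\HH_m^+$ and $\HH_m^-$ be the closed spans of the two families. We prove that
$$
\HH_0=\bigoplus_{m\mid N}\big(\HH_m^+\oplus\HH_m^-\big)
$$
and that the summands are irreducible and pairwise inequivalent. We know of no earlier work which exhibits an irreducible constituent of $\HH_0$ for these groups. As a consequence, a differential operator on $X$ commuting with $\Gamma$ is a scalar, as conjectured by J. Andersen \cite[Conjecture 2.3]{Go4}.

Our proof computes the operators commuting with $\Gamma$, in two steps. First, we show that a pair of generic points has a dense orbit in $X\times X$, unless the two points differ by an obvious symmetry. This uses the density of Dehn twist orbits in tori, in the manner of \cite{PrX,GX,MW}. Second, we show that the kernel of an operator commuting with $\Gamma$ is independent of its first variable on some open subset of $X\times X$.

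The second step has a parallel in the work of G. Massuyeau and V. Turaev \cite{MT}. They use the homotopy intersection form of a surface with boundary to lift Goldman's bracket from traces to arbitrary matrix entries, by formulas with integer coefficients. We also work with matrices before dividing by conjugation. The Dehn twists of a planar subsurface are then integral power series, whose leading terms are Hamiltonian for a Lie--Poisson bracket, proportional to the linear part of their bracket. Iterated commutators of these twists tend to the identity near the trivial representation. This mechanism is due to \'E. Ghys \cite{Gh}, see also \cite{LR}, and J. Rebelo and R. Roeder \cite{RR} applied it to the character varieties of the four-holed sphere. The new point is that the Lie--Poisson bracket also bounds the commutators from below. The two bounds allow us to construct mapping classes which are almost trivial very close to the trivial representation but shear the twist tori further away.

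We do not treat surfaces of genus $2$ or compact groups of other types. It would be interesting to know whether $\HH$ has finite length for every compact semisimple group.

The paper is organized as follows. Section~\ref{flows} recalls the twist flows, and Section~\ref{main} states the main theorem. Its proof occupies Sections~\ref{simple}--\ref{commutant}. We recover a generic representation from simple curves (Section~\ref{simple}) and describe the orbits of pairs (Section~\ref{pairs}). Then we estimate the commutators (Section~\ref{commutators}) and compute the commutant (Section~\ref{commutant}).

Throughout, $g\geq 3$, $N\geq 3$ and $G=\SU(N)$. A \emph{curve} is an oriented simple closed curve which either is nonseparating or bounds a one-holed torus. We write $B\sim B'$ for conjugate matrices and $\|\cdot\|$ for the operator norm of a matrix.

\section{Generic points and twist flows}\label{flows}

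We fix notation and collect standard facts about $X$.

\subsection{The character variety}
The classes of irreducible representations form a dense subset $X^\circ\subset X$, which is a connected real analytic symplectic manifold \cite{AB,Go1}. Let $\mu$ be its Liouville measure, normalized to have mass $1$. The group $\Gamma$ acts ergodically on $(X,\mu)$ by \cite{PX}. We denote by $o\in X$ the class of the trivial representation, and we often use the same letter for a point of $X$ and a representative of it.

The group $\Gamma$ has trivial centre and is generated by the Dehn twists $\tau_c$ about nonseparating curves. Any two such curves are joined by a chain of curves in which consecutive terms cross once; see \cite{FM} for these facts.

\subsection{Generic points}
Finitely many trace functions embed $X$ in a Euclidean space as a semialgebraic set defined over $\QQ$. We call a point \emph{generic} if it lies in no semialgebraic subset of $X$ of smaller dimension defined over $\QQ$. The generic points form a $\Gamma$-invariant set of full measure. Each of the countably many excluded sets lies in the zero set of a polynomial which vanishes at no generic point. Hence, if an analytic map from a connected manifold to $X^\circ$ takes one generic value, then almost all its values are generic.

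Call loops $v_1,\dots,v_n$ with $n\geq 2$ \emph{free} if they can be given arbitrary values in $G$ by a representation of $\pi_1\Sigma$. By Sard's theorem and analyticity, evaluation at free loops is a submersion at almost every irreducible representation. So it pulls null sets back to null sets, and the values at a generic point satisfy no nontrivial conjugation-invariant algebraic equation over $\overline\QQ$. Every element of $G$ is a commutator. Thus any part of a basis of $\pi_1\Sigma'$ is free when $\Sigma'\subset\Sigma$ has genus $2$ and connected boundary. In particular, if $x$ is generic and $c$ is a curve, then the only multiplicative relations between the eigenvalues of $x(c)$ are the powers of $\det x(c)=1$.

\subsection{Twist flows}\label{twist}
On a surface with boundary, the bracket of \cite[\S 7.3]{MT} between a trace and a matrix entry is
$$
\{\tr a,\,b_{uv}\}=2\sum_{p\in\alpha\cap\beta}\varepsilon_p(\alpha,\beta)\,\big(\beta_{*p}\,\alpha_p\,\beta_{p*}\big)_{uv}.
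$$
Here $\alpha,\beta$ are transverse loops representing $a,b$, the sign of a crossing is $\varepsilon_p$, and $\alpha_p$ is the loop $\alpha$ based at $p$. Thus a class function of a curve $c$ moves the holonomy matrices by inserting, at each crossing with $c$, an element which commutes with the holonomy of $c$. On $X$ these motions are Goldman's twist flows \cite{Go2}, which we now recall.

Set $\h=\{s\in\RR^N:\sum s_j=0\}$ and view $e^{is}$ as a diagonal matrix. A \emph{weight} is a linear form on $\h$ with integer coefficients. Write $x(c)=v\,e^{i\theta_c(x)}v^{-1}$ with $\theta_c(x)$ in the alcove $\theta_1\geq\dots\geq\theta_N\geq\theta_1-2\pi$. Where $x(c)$ has distinct eigenvalues, let $\Phi_c^s$ insert $(ve^{is}v^{-1})^{\pm1}$ at the crossings with $c$. This is a Hamiltonian torus action whose moment map is a constant multiple of $\theta_c$. It preserves $\mu$ and $\theta_c$, and
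$$
\tau_c\,x=\Phi_c^{\theta_c(x)}x.
$$
We call it the \emph{$c$-torus}, and we call its generating vector fields the \emph{twist fields} of~$c$.

Suppose that $d$ crosses $c$ once, and let $B$ be the matrix $x(d)$ in an eigenbasis $(e_k)$ of $x(c)$. Up to the sign of $s$, we have $(\Phi^s_cx)(d)\sim Be^{is}$. If $(f_j)$ is an orthonormal eigenbasis of $B$, then
\begin{equation}\label{deriv}
\frac{d}{dt}\Big|_{t=0}\theta_d(\Phi_c^{ts}x)=\pm Ms,\qquad M_{jk}=|\langle f_j,e_k\rangle|^2 .
\end{equation}

Every $\varphi\in\HH$ has an orthogonal expansion $\varphi=\sum_\lambda\varphi_\lambda$ over the weights, where $\varphi_\lambda\circ\Phi_c^s=e^{i\lambda(s)}\varphi_\lambda$. Then
\begin{equation}\label{modes}
\varphi\circ\tau_c^m=\sum_\lambda e^{im\lambda(\theta_c)}\varphi_\lambda .
\end{equation}
So a function invariant under a nonzero power of $\tau_c$ is invariant under the $c$-torus. It follows that the subgroups of finite index in $\Gamma$ act ergodically.

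\section{The spaces $\HH_m^\pm$ and the main theorem}\label{main}

In this section, we redefine the spaces $\HH^\pm_m$ in terms of the symmetries of $X$ and state our main result.

\subsection{Symmetries}
The group $H^1(\Sigma;\ZZ/N)$ of homomorphisms from $\pi_1\Sigma$ to the centre of $G$ acts on $X$ by multiplication. Complex conjugation of matrices gives an involution $\sigma$ of $X$ which commutes with $\Gamma$. Together they generate a finite group $\Omega$ normalized by $\Gamma$. This group preserves $\mu$ and acts freely on the set of generic points.

The eigenspaces of $H^1(\Sigma;\ZZ/N)$ in $\HH_0$ are indexed by $H_1(\Sigma;\ZZ/N)$. Two elements of the latter group lie in the same $\Gamma$-orbit if and only if they have the same order. For a positive divisor $m$ of $N$, let $\HH_m\subset\HH_0$ be the sum of the eigenspaces indexed by the elements of order $N/m$. It is stable under $\sigma$, and we let $\HH_m^\pm$ be its $(\pm1)$-eigenspace. Clearly, $\HH_0$ is the orthogonal sum of the $\Gamma$-invariant spaces $\HH_m^\pm$.

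\subsection{Main theorem}

\begin{theor}\label{thm}
Let $g\geq 3$ and $N\geq 3$. Then the following claims hold.

(i) The algebra of bounded operators on $\HH$ commuting with $\Gamma$ is spanned by the orthogonal projections onto the constants and onto the spaces $\HH_m^\pm$. These spaces are irreducible and pairwise inequivalent representations of $\Gamma$.

(ii) The space $\HH_m^+$ (respectively, $\HH_m^-$) is the closed span of the real (respectively, imaginary) parts of the functions $x\mapsto\tr x(c^m)$ minus their mean values, where $c$ runs over the nonseparating curves.
\end{theor}

For $m=1$, the theorem identifies the closed span of the traces of nonseparating curves, which is the invariant subspace considered by Goldman in \cite[\S 2.2]{Go4}. It consists of all functions that the central characters allow, and it has two irreducible constituents.

\begin{corol}\label{cor}
A linear differential operator with smooth coefficients on $X^\circ$ which commutes with $\Gamma$ is a scalar.
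\end{corol}

Both statements are proved in Section~\ref{end}.

\section{Simple curves and generic representations}\label{simple}

We show that a generic representation is nearly determined by the spectra of simple curves. Lemma~\ref{recon} is in the spirit of Loewy's theorem on principal minors \cite{Lo}. For Hitchin representations, a result of this kind is proved in \cite{BCL}.

\subsection{Reconstruction}\label{gens}
Choose simple loops $u_1,\dots,u_{2g}$ which cross pairwise at the base point and generate $\pi_1\Sigma$ with the relation
$$
u_1u_2^{-1}u_3\cdots u_{2g}^{-1}\cdot u_1^{-1}u_2u_3^{-1}\cdots u_{2g}=1 .
$$
The loops $u_j$ and $u_ju_k$ with $j\neq k$ represent nonseparating curves. A Dehn twist about $u_1$ sends $u_j$ to $u_1u_j$ for all $j\geq 2$. The map $\iota:u_j\mapsto u_j^{-1}$ is a hyperelliptic involution. The loops $u_1,u_2,u_3$ are free.

\begin{lemma}\label{recon}
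Let $x$ be generic and let $y\in X$. Suppose that $x(u_1)=y(u_1)$ is diagonal, and set $B_j=x(u_j)$, $B'_j=y(u_j)$. Suppose that for all diagonal $t\in G$ and all $j,k\geq 2$,
$$
tB'_j\sim tB_j\qquad\text{and}\qquad\tr(tB'_jtB'_k)=\tr(tB_jtB_k).
$$
Then $y=x$ or $y=\sigma(x\circ\iota)$ in $X$.
\end{lemma}

\begin{proof}
By homogeneity, we may compare the coefficients of the monomials in $t_1,\dots,t_N$. The traces of $tB_j$ and $tB_j'$ show that $B_j$ and $B'_j$ have the same diagonal. For $p\neq q$, the coefficient of $t_pt_q$ in the second hypothesis shows that the product of the two linear forms $\sum_ja_j(B_j)_{pq}$ and $\sum_ja_j(B_j)_{qp}$ in the variables $a_j$ is unchanged when $B_j$ is replaced by $B_j'$. So there are numbers $\kappa_{pq}=\kappa_{qp}^{-1}$ such that, for each pair $\{p,q\}$ and both of its orderings, either
$$
(B'_j)_{pq}=\kappa_{pq}(B_j)_{pq}\ \text{ for all }j,\qquad\text{or}\qquad (B'_j)_{pq}=\kappa_{pq}(B_j)_{qp}\ \text{ for all }j.
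$$
Call the pair \emph{straight} in the first case and \emph{swapped} in the second.

For distinct $p,q,r$, set $P^+(B)=B_{pq}B_{qr}B_{rp}$ and $P^-(B)=B_{qp}B_{rq}B_{pr}$. The product $P^+P^-$ takes the same value at $B_j$ and $B'_j$. So does the sum $P^++P^-$, by the coefficient of $t_pt_qt_r$ in $\tr(tB_j)^3$. Thus $P^+(B'_j)$ is one of the numbers $P^\pm(B_j)$.

On the other hand, $P^+(B'_j)=\kappa P(B_j)$, where $\kappa=\kappa_{pq}\kappa_{qr}\kappa_{rp}$ and $P$ is the monomial obtained from $P^+$ by reversing the swapped pairs. Hence $\kappa$ is the value at $B_2$ of one of the functions $P^\pm/P$, and also the value at $B_3$ of one of them. Since $x$ is generic, both functions must be constant. This means that the three pairs have the same type and that $\kappa=1$.

Therefore all pairs have the same type and $\kappa_{pq}=d_p/d_q$ for some numbers $d_p$. After a diagonal conjugation, either $y(u_j)=x(u_j)$ for all $j$, or $y(u_j)$ is the transpose of $x(u_j)$ for all $j$. The second case is $y=\sigma(x\circ\iota)$.
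\end{proof}

\subsection{Spanning by twist fields}

\begin{lemma}\label{span}
At a generic point $x$, the twist fields of the nonseparating curves span $T_xX$. So do the twist fields of the curves bounding one-holed tori. In each case one finite set of curves suffices for all generic points.
\end{lemma}

\begin{proof}
By symplectic duality, we must show that the differentials $d\theta_c$ span $T^*_xX$. The last claim then follows from analyticity and genericity.

Consider the functions $\tr(c^k)$ with $c$ nonseparating. Their differentials have maximal joint rank near $x$, so their common kernel defines a foliation there. If $y$ is on the leaf of $x$, then $y(c)\sim x(c)$ for all nonseparating $c$. Apply this to $u_1$, $u_1^nu_j$ and $u_1^nu_ju_1^nu_k$ with $j\neq k$. The powers of $x(u_1)$ are dense in the diagonal torus, so the hypotheses of Lemma~\ref{recon} hold. Hence the leaf is a point, which proves the first claim.

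Now take standard generators $a_j,b_j$ and the nonseparating curve $c=b_1^{-1}a_2$. There is an automorphism of $\pi_1\Sigma$ which fixes $b_1,a_2$, multiplies $a_1,b_2$ on the left by $c$, and conjugates the other generators by $c$. So $[c^na_1,b_1]$ bounds a one-holed torus for every $n$. In an eigenbasis of $x(c)$, and with $\theta=\theta_c$,
$$
\tr x([c^na_1,b_1])=\sum_{p,q}e^{in(\theta_p-\theta_q)}\,x(a_1b_1a_1^{-1})_{pq}\;x(b_1^{-1})_{qp}.
$$
The frequencies with $p\neq q$ are distinct. Their coefficients are nonzero, because $c,a_1,b_1$ are free. Suppose that a tangent vector $w$ annihilates all these functions. Differentiating along $w$ and looking at the terms linear in $n$, we obtain $d\theta_c(w)=0$. Using $\Gamma$, we see that a vector annihilating $\theta_e$ for all curves $e$ bounding one-holed tori annihilates $\theta_c$ for all nonseparating $c$. Such a vector is zero.
\end{proof}

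\section{Orbits of pairs}\label{pairs}

We describe the closure of the $\Gamma$-orbit of a pair of generic points. The pair itself need not be generic in $X\times X$.

\subsection{Closed sets saturated by subtori}
Suppose that a countable $\QQ$-subspace $L_c\subset\RR$ is given for each nonseparating curve $c$. For generic $x$, let $S_c(x)\subset\h$ be the common kernel of the weights $\lambda$ such that $\lambda(\theta_c(x))\in L_c$.

\begin{lemma}\label{closed}
Let $Y\subset X$ be a closed set such that $\Phi_c^sx\in Y$ for all generic $x\in Y$, all nonseparating $c$ and all $s\in S_c(x)$. If $S_c(x)\neq0$ for some such $x$ and $c$, then $Y=X$.
\end{lemma}

\begin{proof}
Among the connected analytic submanifolds of $X^\circ$ which lie in $Y$ and contain a generic point, pick one of maximal dimension. Call it $W$, and let $x\in W$ be generic. By assumption $\dim W\geq1$.

Let $S_c$ be the common kernel of the weights $\lambda$ such that $\lambda\circ\theta_c$ is constant near $x$ in $W$. Almost every $x'\in W$ near $x$ is generic and satisfies $S_c(x')\supset S_c$. Since $Y$ is closed, it contains $\Phi^s_cx'$ for all $s\in S_c$ and all $x'\in W$ near $x$. By maximality, the corresponding twist fields are tangent to $W$ at $x$.

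By Lemma~\ref{span}, $S_c\neq 0$ for some $c$. Pick a rational vector $s\neq0$ in $S_c$, and let $d$ cross $c$ once. For a weight $\lambda\neq0$, the number $\lambda(Ms)$ from \eqref{deriv} is not identically zero as a function of the two eigenbases, since it is nonzero for a suitable permutation matrix $M$. So it is nonzero at $x$, and $\lambda\circ\theta_d$ is not constant near $x$ in $W$. Thus $S_d=\h$. Following chains of curves, we obtain $S_d=\h$ for all nonseparating $d$. By Lemma~\ref{span} again, $W$ is open.

Finally, $S_c(x')=\h$ for almost all $x'\in X$. So $Y$ is invariant under all $\tau_c$ modulo null sets. It is closed and has positive measure, and hence $Y=X$ by ergodicity.
\end{proof}

Taking $L_c=\QQ\pi$, we see that \emph{every generic point has a dense $\Gamma$-orbit}.

\subsection{Eigenvalues along a twist flow}
For $B\in G$, let $\theta(B)$ be the point of the alcove such that $B\sim e^{i\theta(B)}$. The symmetric group $\mathfrak S_N$ acts on $\h$ in the usual way.

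\begin{lemma}\label{series}
Let $B,B'\in G$ have distinct eigenvalues and no vanishing minors. Suppose that for some $q_1,q_2\in\GL(\h_\QQ)$, some $\eta\in\h$ and all small $s\in\h$,
\begin{equation}\label{rel}
\theta(B'e^{iq_1s})=q_2\,\theta(Be^{is})+\eta .
\end{equation}
Then $q_1$ and $q_2$ lie both in $\mathfrak S_N$ or both in $-\mathfrak S_N$. In the first case $B'\sim\zeta B$ with $\zeta^N=1$.
\end{lemma}

\begin{proof}
We first expand the eigenvalues of $Bt$ for complex $t=e^{is}$ with $|t_1|\gg\dots\gg|t_N|$. Set $\alpha_k(s)=s_{k+1}-s_k$ and $v_k=e^{i\alpha_k(s)}$, and write the eigenvalues as $t_k\ell_k$. Let $\Delta_k$ and $\Delta_k'$ be the principal minors of $B$ on $\{1,\dots,k\}$ and $\{1,\dots,k-1,k+1\}$. Dividing the $k$-th coefficient of the characteristic polynomial by $t_1\cdots t_k$ gives polynomial equations
$$
\ell_1\cdots\ell_k+\ell_1\cdots\ell_{k-1}\ell_{k+1}v_k+O(|v|^2)=\Delta_k+\Delta'_kv_k+O(|v|^2)
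$$
for $k<N$, and $\ell_1\cdots\ell_N=1$. By the implicit function theorem, the $\ell_k$ are holomorphic near $v=0$, and
$$
\log(\ell_1\cdots\ell_k)=\log\Delta_k+c_kv_k+O(|v|^2),\qquad c_k=\frac{\Delta_k\Delta'_k-\Delta_{k-1}\Delta_{k+1}}{\Delta_k^2}.
$$
The numerator of $c_k$ is a product of two minors by the Desnanot--Jacobi identity, so $c_k\neq0$. Thus $\theta(Be^{is})$ has a branch
$$
s+\mathrm{const}+\sum_\beta V_\beta\,e^{i\beta(s)},
$$
where $\beta$ runs over the nonzero sums of the simple roots $\alpha_k$, and $V_{\alpha_k}$ is a nonzero multiple of the coroot $\alpha_k^\vee$. A similar expansion holds in every Weyl chamber, and also for $B'$.

Choose a direction $s_0$ such that neither $s_0$ nor $q_1s_0$ lies on a wall. Continue \eqref{rel} analytically, avoiding the two discriminants, to the tube where $\operatorname{Im}s$ is near a large multiple of $s_0$. Let $\alpha_k$ and $\alpha'_k$ be the simple roots of the two chambers involved. We obtain
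$$
q_1s+\sum_{\beta'}V'_{\beta'}e^{i\beta'(q_1s)}=q\Big(s+\sum_\beta V_\beta e^{i\beta(s)}\Big)+\mathrm{const}
$$
for some $q\in\mathfrak S_Nq_2\mathfrak S_N$. The two series are periodic in $\operatorname{Re}s$ under a common lattice. Hence $q=q_1$ and the series agree term by term.

The exponents which occur on the two sides generate the same semigroup, and the simple roots are its indecomposable elements. After renumbering, we therefore have $\alpha'_k\circ q=\alpha_k$, and $q\alpha_k^\vee$ is a multiple of $\alpha_k'^\vee$. Evaluation of $\alpha'_k$ shows that $q\alpha_k^\vee=\alpha_k'^\vee$. So $q$ is an automorphism of the root system, that is, $q\in\pm\mathfrak S_N$.

Suppose that $q\in\mathfrak S_N$. Permuting the bases, we may assume that $q_1=1$ and that the chamber is the one considered first. The eigenvalues of $B't$ in the tube are then $\zeta_kt_k\ell_k$ with constant $\zeta_k$. If $\zeta_1=\dots=\zeta_k$, then
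$$
\sum_{j>k}(\zeta_j-\zeta_1)t_j\ell_j=\tr\big((B'-\zeta_1B)t\big).
$$
The monomial $t_{k+1}v_k$ does not occur on the right. On the left its coefficient is $-(\zeta_{k+1}-\zeta_1)\ell_{k+1}(0)c_k$. So $\zeta_{k+1}=\zeta_1$, and by induction all $\zeta_k$ equal one number $\zeta$. The characteristic polynomials of $B't$ and $\zeta Bt$ agree in the tube, and hence at $t=1$.
\end{proof}

\subsection{A dichotomy}

\begin{theor}\label{dicho}
If $x,y\in X$ are generic, then either $y\in\Omega x$ or the $\Gamma$-orbit of $(x,y)$ is dense in $X\times X$.
\end{theor}

\begin{proof}
Let $Z$ be the orbit closure, and assume that $Z\neq X\times X$. All curves in this proof are nonseparating.

Let $(x',y')\in Z$ with both points generic. Let $L_c$ be the $\QQ$-span of $\pi$ and the coordinates of $\theta_c(y')$. By Kronecker's theorem applied to $\tau_c$, the set $Y=\{x'':(x'',y')\in Z\}$ satisfies the first hypothesis of Lemma~\ref{closed}. We have $Y\neq X$, because $\Gamma y'$ is dense. So $S_c(x')=0$ for all $c$. By genericity, this means that
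$$
\theta_c(y')=q\,\theta_c(x')+\eta
$$
for a unique $q\in\GL(\h_\QQ)$ and a unique $\eta\in\pi\h_\QQ$. Let $(q_c,\eta_c)$ be these data for the pair $(x,y)$.

By Kronecker's theorem, $Z$ contains $(\Phi_c^sx,\Phi_c^{q_cs}y)$ for all $s\in\h$. For almost all $s$ both points are generic. Given a curve $d$, one of the countably many possible relations for $d$ therefore holds on a set of small $s$ of positive measure. By analyticity it holds for all small $s$, including $s=0$. Thus
\begin{equation}\label{along}
\theta_d(\Phi_c^{q_cs}y)=q_d\,\theta_d(\Phi_c^sx)+\eta_d .
\end{equation}
When $d$ crosses $c$ once, Lemma~\ref{series} applies to \eqref{along}. Following chains of curves, we find that all $q_c$ lie in $\mathfrak S_N$ or all lie in $-\mathfrak S_N$. Replacing $y$ by $\sigma y$ if necessary, we assume the former. Then $y(d)\sim\zeta(d)x(d)$ for every $d$, where $\zeta(d)^N=1$. By \eqref{along} and analyticity,
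\begin{equation}\label{along2}
(\Phi_c^{q_cs}y)(d)\sim\zeta(d)\,(\Phi_c^sx)(d)\qquad\text{for all }c,d,s.
\end{equation}

Use the loops of Section~\ref{gens}. Taking $c=u_j$, $d=u_k$ and $s=\pm\theta_c(x)$ in \eqref{along2} gives $\zeta(u_ju_k)=\zeta(u_j)\zeta(u_k)$. We multiply $y$ by the central character with values $\zeta(u_j)^{-1}$. Then \eqref{along2} holds with a new function $\zeta$, equal to $1$ on all $u_j$ and $u_ju_k$. For $c=u_1$ this is the hypothesis of Lemma~\ref{recon}. So $y=x$ or $y=\sigma(x\circ\iota)$.

In the second case $\tr x(\iota(d)^{-1})=\zeta(d)\tr x(d)$ for all $d$. Since $x$ is generic, these identities hold on all of $X$, and evaluation at $o$ gives $\zeta(d)=1$. Non-isotopic unoriented curves have different trace functions already on representations in $\SU(2)$, by \cite[Theorem 1.1]{CM}. So $\iota$ fixes every nonseparating curve up to orientation, and is central in $\Gamma$. This is impossible for $g\geq 3$.
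\end{proof}

\section{Commutators near the trivial representation}\label{commutators}

We construct mapping classes which tend to the identity near $o$, and we bound their speed of convergence from both sides.

\subsection{The sequence $\gamma_n$}\label{sequence}
Let $Q$ be a disc with three holes. View $\Sigma$ as the double of $Q$ with $g-3$ handles added to the second copy. Place the base point on the outer boundary of $Q$ and join it to the holes by disjoint arcs $l_1,l_2,l_3$. Let $z_1,z_2,z_3$ be the resulting loops around the holes. The group $\pi_1\Sigma$ retracts onto $\pi_1Q$. So these loops are free, and the curves $z_1z_2$ and $z_2z_3$ are nonseparating.

A mapping class of $Q$ fixing the boundary acts by
\begin{equation}\label{artin}
z_j\longmapsto w_jz_jw_j^{-1},\qquad l_j\longmapsto w_jl_j
\end{equation}
for certain words $w_j$ in $z_1,z_2,z_3$. Let $\gamma_0$ and $\gamma_1$ be the Dehn twists about $z_1z_2$ and $z_2z_3$. Their words are $(z_1z_2,z_1z_2,1)$ and $(1,z_2z_3,z_2z_3)$. Set
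$$
\gamma_{n+1}=[\gamma_n,\gamma_{n-1}],\qquad k_0=k_1=1,\qquad k_{n+1}=k_n+k_{n-1},
$$
and let $w_{n,j}$ be the words of $\gamma_n$. From now on we also regard $z_j$ and $l_j$ as variables in $\GL_N(\CC)$, on which $\gamma_n$ acts by \eqref{artin}.

\subsection{The upper bound}

\begin{lemma}\label{upper}
There are $C>0$ and $0<r_0<1/(2C)$ such that $\|w_{n,j}(z)-1\|\leq(Cr)^{k_n}$ for all $n,j$ whenever $\max_j\|z_j-1\|\leq r\leq r_0$.
\end{lemma}

\begin{proof}
We follow \cite{Gh,LR}. Suppose that holomorphic maps $f^{\pm1}$ and $h^{\pm1}$ move the points of a ball by at most $\epsilon$ and $\epsilon'$. Apply the Cauchy estimates to
$$
fh-hf=\big((f-\id)\circ h-(f-\id)\big)-\big((h-\id)\circ f-(h-\id)\big).
$$
They show that $[f,h]^{\pm1}$ moves points by at most $2\epsilon\epsilon'/\delta$ on the ball whose radius is smaller by $\delta+4\max(\epsilon,\epsilon')$.

Use the coordinates $(z_j-1)/(4r)$ and $l_j-1$, with the maximum of their norms. On the ball of radius $1/2$, the maps $\gamma_0^{\pm1}$ and $\gamma_1^{\pm1}$ move points by $O(r)$. Take $\delta=2^{-n-5}$ when forming $\gamma_{n+1}$. The displacements $\epsilon_n$ then satisfy $\epsilon_{n+1}\leq2^{n+6}\epsilon_n\epsilon_{n-1}$. So the numbers $\tilde\epsilon_n=2^{10}4^n\epsilon_n$ satisfy $\tilde\epsilon_{n+1}\leq\tilde\epsilon_n\tilde\epsilon_{n-1}$, and $\epsilon_n\leq(Cr)^{k_n}$ for a constant $C$. For small $r$ the total loss of radius is less than $1/4$. It remains to evaluate at $l_j=1$.
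\end{proof}

Let $V_r\subset X$ be the set where $\|x(z_j)-1\|\leq r$ for $j=1,2,3$. It is a compact neighborhood of $o$, invariant under the mapping classes of $Q$. The map $\gamma_n$ changes a given loop of $\Sigma$ by inserting the words $w_{n,j}^{\pm1}$ a bounded number of times. Metrize $\Hom(\pi_1\Sigma,G)$ by the values on generators. Then, for $r\leq r_0$, the map $\gamma_n$ moves the representations in $V_r$ by $O((Cr)^{k_n})$.

\subsection{The leading term}
Write $z_j=1+\xi_j$. By \cite[\S 8.3]{MT}, the quasi-Poisson bracket of $Q$ is given by
\begin{align*}
\{(z_u)_{ij},(z_u)_{kl}\}&=(z_u^2)_{kj}\delta_{il}-\delta_{kj}(z_u^2)_{il},\\
\{(z_u)_{ij},(z_v)_{kl}\}&=\delta_{kj}(z_uz_v)_{il}+(z_vz_u)_{kj}\delta_{il}-(z_u)_{kj}(z_v)_{il}-(z_v)_{kj}(z_u)_{il}
\end{align*}
for $u<v$. The second expression is $O(\xi^2)$. Up to the factor $-2$, the linear part of the bracket is thus the Lie--Poisson bracket $\{\,,\}_0$ on $\mathfrak{gl}_N^3$, for which the Hamiltonian derivation of a polynomial $h$ is
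$$
D_h=\{h,-\}_0,\qquad D_h\,\xi_j=[\nabla_jh,\xi_j].
$$
Here the gradient is taken with respect to the trace form. Set
$$
h_0=\tr(\xi_1\xi_2),\qquad h_1=\tr(\xi_2\xi_3),\qquad h_{n+1}=\{h_n,h_{n-1}\}_0 .
$$
The polynomial $h_n$ is homogeneous of degree $k_n+1$.

\begin{lemma}\label{leading}
For one of the curves $c=z_1z_2$ and $c=z_2z_3$, there is an infinite set $I$ of integers with the following property. For $n\in I$, the function $F_n=\tr c\circ\gamma_n-\tr c$ is a power series in the entries of the $\xi_j$ with integer coefficients, and its homogeneous part of degree $k_n+2$ is nonzero.
\end{lemma}

\begin{proof}
Integrality is clear from $z_j^{-1}=1-\xi_j+\xi_j^2-\cdots$. By \eqref{artin}, the twists $\gamma_0$ and $\gamma_1$ act on power series as $\id+D_{h_0}$ and $\id+D_{h_1}$, up to terms raising the degree by more than $1$. By induction, $\gamma_n$ acts as $\id\pm D_{h_n}$ up to terms raising the degree by more than $k_n$. The functions $\tr\xi_j$ are invariant. So the part of $F_n$ of degree $k_n+2$ is $\pm\{h_n,h_0\}_0$ for the first curve and $\pm\{h_n,h_1\}_0$ for the second.

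Restrict to skew-Hermitian $\xi_j$, where all $h_n$ are real. The flow of $D_{h_n}$ preserves the volume and the norms of the $\xi_j$. So $D_{h_n}$ is skew-symmetric for the Gaussian scalar product on polynomials. Since $h_{n+2}=-D_{h_n}^2h_{n-1}$, we obtain
$$
\langle h_{n+2},h_{n-1}\rangle=\langle h_{n+1},h_{n+1}\rangle .
$$
As $h_2=\pm\tr(\xi_1[\xi_2,\xi_3])\neq0$, it follows that all $h_n$ are nonzero. If $h_n$ with $n\geq1$ commuted with both $h_0$ and $h_1$, it would commute with $h_{n-1}$, and $h_{n+1}$ would vanish. So one of the two curves works for infinitely many $n$.
\end{proof}

\subsection{The lower bound}
Fix $c$ and $I$ as in Lemma~\ref{leading}, and set
$$
\delta_n=\theta_c\circ\gamma_n-\theta_c .
$$
This function depends only on the values of $z_1,z_2,z_3$. It tends to $0$ uniformly on $V_{r_0}$.

We recall a consequence of the two-constants theorem \cite[Chapter 4]{Kl}. Let $f_n$ be holomorphic functions on a connected complex manifold, defined and uniformly bounded on each relatively compact open set for large $n$. If $k_n^{-1}\log|f_n|\to-\infty$ uniformly on a non-pluripolar set, then the same holds locally uniformly on the whole manifold. A set of positive measure in $\RR^d$ is non-pluripolar in $\CC^d$.

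\begin{lemma}\label{lower}
There is $0<r_1<r_0$ with the following property. If $\lambda\neq0$ is a weight and $E\subset V_{r_1}$ has positive measure, then $k_n^{-1}\log|\lambda(\delta_n)|$ does not tend to $-\infty$ in measure on $E$ as $n\to\infty$ in $I$.
\end{lemma}

\begin{proof}
Say $c=z_1z_2$; the other case is the same. Let $\mathcal B\subset\SL_N(\CC)^3$ be the set where $\log z_1$, $\log c$ and $\log z_3$ lie in a small ball, chosen so that Lemma~\ref{upper} applies on $\mathcal B$. Choose $r_1$ so that the triples coming from $V_{r_1}$ lie in $\mathcal B$.

Let $\widetilde{\mathcal B}$ be the manifold of points of $\mathcal B$ at which $\log c$ has distinct eigenvalues, together with an ordering of these eigenvalues. It is connected. Indeed, the regular semisimple elements of $\mathfrak{sl}_N(\CC)$ with ordered eigenvalues form a connected space, and paths in it can be scaled into the ball. Since $\gamma_n\to\id$ on $\mathcal B$, the function $\delta_n$ extends holomorphically to each relatively compact open subset of $\widetilde{\mathcal B}$ for large $n$, and it tends to $0$ there.

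Suppose that the convergence in measure holds. Pass to a subsequence converging almost everywhere on $E$, and recall that $z_1,z_2,z_3$ are free. By Egorov's theorem, the convergence is uniform on a subset of $G^3$ of positive measure. Hence it is locally uniform on $\widetilde{\mathcal B}$.

All orderings of the eigenvalues occur in $\widetilde{\mathcal B}$, and the permutations of $\lambda$ span $\h^*$. So $k_n^{-1}\log|\delta_n|\to-\infty$, and therefore $k_n^{-1}\log|F_n|\to-\infty$, uniformly on an open subset of $\mathcal B$. The latter convergence is then locally uniform on $\mathcal B$. Multiplying the $z_j$ by scalars $s_j$ multiplies $F_n$ by $s_1s_2$. So the convergence is uniform on a neighborhood of $(1,1,1)$ in $\GL_N(\CC)^3$. By the Cauchy inequalities, the Taylor coefficients of $F_n$ of degree $k_n+2$ tend uniformly to $0$. They are integers, so they vanish for large $n$. This contradicts Lemma~\ref{leading}.
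\end{proof}

\section{From commutators to the commutant}\label{commutant}

In this section, $A$ is a bounded operator on $\HH$ commuting with $\Gamma$. For $V\subset X$, we write $L^2(V)$ for the space of functions vanishing outside $V$. Inclusions between measurable sets are understood modulo null sets.

\subsection{Amplification by a Dehn twist}
Let $c$ be a nonseparating curve and $V$ a neighborhood of $o$. Let $J_c(V)\subset X$ be the largest set on which $\varphi_\lambda=0$ for all $\varphi\in AL^2(V)$ and all weights $\lambda\neq0$. This set is invariant under the $c$-torus, and on it the functions in $AL^2(V)$ are constant along the orbits of that torus. It grows as $V$ shrinks.

\begin{lemma}\label{amplify}
There is a neighborhood $U_c$ of $o$ such that $\mu(U_c\setminus J_c(V))\to0$ as $V$ shrinks to $o$.
\end{lemma}

\begin{proof}
Since $\Gamma$ fixes $o$ and is transitive on nonseparating curves, we may assume that $c$ is the curve of Lemma~\ref{leading}. Put $U_c=U=V_{r_1}$ and $\tau=\tau_c$. Fix $0<r\leq r_1$, and let $M_n$ be the integer part of $(Cr)^{-k_n/2}$.

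The map $\tau^m$ of $\Hom(\pi_1\Sigma,G)$ has Lipschitz constant $O(m)$ and preserves $V_r$. By Section~\ref{commutators}, the maps $\tau^m\gamma_n\tau^{-m}$ with $0\leq m<M_n$ therefore tend to the identity on $V_r$, uniformly in $m$. They preserve $V_r$ and $\mu$. So for $f\in L^2(V_r)$ we have
\begin{equation}\label{rigid}
\max_{0\leq m<M_n}\|f\circ\tau^m\circ\gamma_n-f\circ\tau^m\|\longrightarrow0 .
\end{equation}
Since $A$ commutes with $\Gamma$, the function $\varphi=Af$ also satisfies \eqref{rigid}.

The maps $\gamma_n$ tend to the identity on $U$, so $\varphi_\lambda\circ\gamma_n\to\varphi_\lambda$ in $L^2(U)$ for each $\lambda$. Let $\Lambda$ be a finite set of weights, and let $\epsilon$ be the norm of $\sum_{\lambda\notin\Lambda}\varphi_\lambda$. By \eqref{modes} and \eqref{rigid},
$$
\limsup_n\ \max_{0\leq m<M_n}\Big\|\sum_{\lambda\in\Lambda}\varphi_\lambda\,e^{im\lambda(\theta_c)}\big(e^{im\lambda(\delta_n)}-1\big)\Big\|_{L^2(U)}\leq2\epsilon .
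$$
Square the norm and average over $m$. The cross terms tend to $0$ by dominated convergence, because $\delta_n\to0$ and $(\lambda-\lambda')(\theta_c)\notin2\pi\ZZ$ almost everywhere for $\lambda\neq\lambda'$. Letting $\Lambda$ grow, we obtain for every $\lambda$
$$
\int_U|\varphi_\lambda|^2\,\frac1{M_n}\sum_{m=0}^{M_n-1}\big|e^{im\lambda(\delta_n)}-1\big|^2\,d\mu\longrightarrow0 .
$$
As $\delta_n\to0$, it follows that
\begin{equation}\label{small}
M_n\,\lambda(\delta_n)\to0\quad\text{in measure on }U\cap\{\varphi_\lambda\neq0\}.
\end{equation}

Let $r$ run through a sequence decreasing to $0$. Let $\Lambda_r(x)$ be the $\QQ$-span of the weights $\lambda$ such that $\varphi_\lambda(x)\neq0$ for some $\varphi$ in a fixed countable dense subset of $AL^2(V_r)$. For almost every $x$, these spaces decrease with $r$ and hence stabilize. Suppose that their limit is nonzero on a subset of $U$ of positive measure. Then there are a weight $\lambda\neq0$ and a set $E\subset U$ of positive measure such that $\lambda\in\Lambda_r(x)$ for all $r$ and all $x\in E$.

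By \eqref{small} and linearity, $(Cr)^{-k_n/2}\lambda(\delta_n)\to0$ in measure on $E$ for every $r$. Thus $k_n^{-1}\log|\lambda(\delta_n)|\to-\infty$ in measure on $E$, contrary to Lemma~\ref{lower}. So $\mu(U\setminus J_c(V_r))\to0$, and the lemma follows.
\end{proof}

\subsection{An open set on which the kernel is flat}

\begin{lemma}\label{box}
There are nonempty open sets $O,V\subset X$ such that every function in $AL^2(V)$ is almost everywhere constant on $O$.
\end{lemma}

\begin{proof}
Let $\mathcal F(V)$ be the $\sigma$-algebra generated by the functions in $AL^2(V)$, and set $D=\dim X$. We first show that $\mathcal F(V)$ has an atom for some neighborhood $V$ of $o$.

Take the finite set of nonseparating curves $c$ given by Lemma~\ref{span}. Let $U$ be the intersection of their neighborhoods $U_c$, and pick a generic point $x_0$ in the interior of $U$. Choose one-parameter subgroups $\Psi_1,\dots,\Psi_D$ of the tori of these curves whose fields form a basis at $x_0$. For $t\in\RR^D$ put
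$$
\Psi^t=\Psi_D^{t_D}\circ\dots\circ\Psi_1^{t_1}.
$$
Choose a ball $O'$ about $x_0$ and a cube $K=[0,\delta]^D$ so small that, for $x\in O'$, the map $t\mapsto\Psi^tx$ embeds $K$ and all the intermediate points $\Psi_j^{t_j}\cdots\Psi_1^{t_1}x$ lie in $U$. By Lemma~\ref{amplify}, there is a neighborhood $V$ of $o$ such that $J=\bigcap_cJ_c(V)$ satisfies $\mu(U\setminus J)<\mu(O')/(2D)$.

The flows preserve $\mu$. So for each $t\in K$, at least half of $O'$ consists of points $x$ whose $D$ intermediate points lie in $J$. For almost all such $x$, we have $\varphi(\Psi^tx)=\varphi(x)$ for all $\varphi$ in a countable dense subset of $AL^2(V)$. By Fubini's theorem, some $x$ has this property for a set of $t$ of positive measure. Thus all these functions are constant on a set $Y_0$ of positive measure.

We now enlarge $Y_0$. Let $x_1$ be a generic density point of $Y_0$. Choose new flows $\Psi_1,\dots,\Psi_D$ whose fields form a basis at $x_1$, where $\Psi_j$ lies in the torus of a curve $e_j$ bounding a one-holed torus. In suitable generators, $\tau_{e_j}$ conjugates two generators and fixes the others. So $o$ has arbitrarily small $\tau_{e_j}$-invariant open neighborhoods. Choose such neighborhoods $V\supset V^{(1)}\supset\dots\supset V^{(D)}$, and let $Y_j$ be the atom of $\mathcal F(V^{(j)})$ containing $Y_{j-1}$.

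The twist $\tau_{e_j}$ preserves $AL^2(V^{(j)})$, so it permutes the finitely many atoms of measure $\mu(Y_j)$. Some power of it preserves $Y_j$. By Section~\ref{twist}, $Y_j$ is invariant under $\Psi_j$. Therefore $\Psi^tY_0\subset Y_D$ for all $t$.

Let $\chi\geq0$ be a smooth function supported near $0\in\RR^D$ with $\chi(0)>0$. The function
$$
x\longmapsto\int\chi(t)\,\mathbf 1_{Y_0}\big((\Psi^t)^{-1}x\big)\,dt
$$
vanishes almost everywhere outside $Y_D$. The change of variable $t\mapsto(\Psi^t)^{-1}x$ shows that it is continuous near $x_1$ and positive at $x_1$. So $Y_D$ contains an open set $O$, and the pair $O,V^{(D)}$ is as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm} and Corollary \ref{cor}}\label{end}
Let $E_0$ be the projection of $\HH$ onto the constants. Let $x,y$ be generic with $y\notin\Omega x$. By Theorem~\ref{dicho}, the orbit of $(x,y)$ meets the open set $O\times V$ of Lemma~\ref{box}. The orbit of $(y,x)$ meets the corresponding set for $A^*$. Since $A$ commutes with $\Gamma$, the pair $(x,y)$ has an open neighborhood $O_1\times O_2$ such that the functions in $AL^2(O_2)$ are constant on $O_1$ and the functions in $A^*L^2(O_1)$ are constant on $O_2$. Thus
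\begin{equation}\label{flat}
\mathbf 1_{O_1}(A-aE_0)\mathbf 1_{O_2}=0
\end{equation}
for some $a\in\CC$. The number $a$ is the same for overlapping boxes $O_1\times O_2$, and it is unchanged when a box is moved by $\Gamma$. By density of the orbits, it is independent of $(x,y)$. Set $A'=A-aE_0$.

Let $K_1,K_2$ be compact sets of generic points with $K_1\cap\Omega K_2=\emptyset$. Covering $K_1\times K_2$ by finitely many boxes satisfying \eqref{flat}, we obtain $\mathbf 1_{K_1}A'\mathbf 1_{K_2}=0$. By inner regularity, $A'$ commutes with multiplication by every $\Omega$-invariant indicator function. As $\Omega$ acts freely almost everywhere, $A'$ can be written uniquely as
$$
A'=\sum_{\omega\in\Omega}a_\omega\,\omega\qquad\text{with }a_\omega\in L^\infty(X).
$$
The functions $a_\omega$ are invariant under the subgroup of $\Gamma$ centralizing $\Omega$. This subgroup has finite index, so they are constant.

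Hence $A'=A_0+A_1\sigma$, where $A_0$ and $A_1$ are $\Gamma$-invariant elements of the group algebra of $H^1(\Sigma;\ZZ/N)$. Their Fourier transforms are constant on the $\Gamma$-orbits in $H_1(\Sigma;\ZZ/N)$. So $A$ is a scalar on the constants and on each space $\HH_m^\pm$.

For a nonseparating curve $c$, the class $m[c]$ has order $N/m$. The real and imaginary parts of $x\mapsto\tr x(c^m)$ are nonconstant, and after subtraction of their mean values they lie in $\HH_m^+$ and $\HH_m^-$ respectively. So these spaces are nonzero, and claim (i) follows from Schur's lemma. The closed spans in claim (ii) are nonzero invariant subspaces of the $\HH_m^\pm$. Therefore claim (ii) follows from (i).

Finally, let $\mathcal D$ be a differential operator commuting with $\Gamma$. On $C_c^\infty(X^\circ)$ it has a formal adjoint, so it is closable. Its closure commutes with $\Gamma$ and is thus affiliated with the commutant. The commutant is finite-dimensional, so the closure belongs to it and has the form $aE_0+\sum_\omega a_\omega\omega$. Apply this operator to functions supported in a small ball about a generic point. Since $\mathcal D$ does not increase supports, we obtain $a=0$ and $a_\omega=0$ for $\omega\neq1$. \qed

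\subsection{Remarks}
1. The assumption $g\geq3$ provides the free triples of loops used in Sections~\ref{simple} and~\ref{commutators}. It is also used at the end of the proof of Theorem~\ref{dicho}. In genus $2$ the hyperelliptic involution is central in $\Gamma$, so it would have to be added to $\Omega$.

2. For an abelian group $G$, the polynomials $h_n$ with $n\geq2$ vanish, and there is no analogue of Lemma~\ref{lower}. This is consistent with the infinite decomposition for $\operatorname{U}(1)$ described in \cite[\S 2.2]{Go4}.

\begin{thebibliography}{CMS}

\bibitem[AB]{AB} M. F. Atiyah, R. Bott, \emph{The Yang--Mills equations over Riemann surfaces.} Philos. Trans. Roy. Soc. London Ser. A 308 (1983), 523--615.

\bibitem[Bo]{Bo} Y. Bouilly, \emph{On the Torelli group action on compact character varieties.} \texttt{arXiv:2001.08397}.

\bibitem[BCL]{BCL} M. Bridgeman, R. Canary, F. Labourie, \emph{Simple length rigidity for Hitchin representations.} Adv. Math. 360 (2020), 106901.

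\bibitem[CM]{CM} L. Charles, J. March\'e, \emph{Multicurves and regular functions on the representation variety of a surface in $\SU(2)$.} Comment. Math. Helv. 87 (2012), 409--431.

\bibitem[CMS]{CMS} D. Chasteen-Boyd, S. Maloni, S. Schlich, \emph{Dynamics and geometry of character varieties for surface groups.} Preprint (2026) \texttt{arXiv:2607.06473}.

\bibitem[FM]{FM} B. Farb, D. Margalit, \emph{A primer on mapping class groups.} Princeton University Press, 2012.

\bibitem[FuM]{FuM} L. Funar, J. March\'e, \emph{The first Johnson subgroups act ergodically on $\SU_2$-character varieties.} J. Differential Geom. 95 (2013), 407--418.

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e.} Bol. Soc. Brasil. Mat. 24 (1993), 137--178.

\bibitem[Go1]{Go1} W. M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces.} Adv. in Math. 54 (1984), 200--225.

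\bibitem[Go2]{Go2} W. M. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations.} Invent. Math. 85 (1986), 263--302.

\bibitem[Go3]{Go3} W. M. Goldman, \emph{Ergodic theory on moduli spaces.} Ann. of Math. (2) 146 (1997), 475--507.

\bibitem[Go4]{Go4} W. M. Goldman, \emph{Mapping class group dynamics on surface group representations.} Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006, 189--214. Numbering as in \texttt{arXiv:math/0509114}.

\bibitem[Go5]{Go5} W. M. Goldman, \emph{The mapping class group acts reducibly on $\SU(n)$-character varieties.} \texttt{arXiv:math/0509115}.

\bibitem[GX]{GX} W. M. Goldman, E. Z. Xia, \emph{Ergodicity of mapping class group actions on $\SU(2)$-character varieties.} Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 591--608.

\bibitem[Kl]{Kl} M. Klimek, \emph{Pluripotential theory.} Oxford University Press, 1991.

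\bibitem[Lo]{Lo} R. Loewy, \emph{Principal minors and diagonal similarity of matrices.} Linear Algebra Appl. 78 (1986), 23--64.

\bibitem[LR]{LR} F. Loray, J. C. Rebelo, \emph{Minimal, rigid foliations by curves on $\mathbb{CP}^n$.} J. Eur. Math. Soc. 5 (2003), 147--201.

\bibitem[MW]{MW} J. March\'e, M. Wolff, \emph{Transitivity of normal subgroups of the mapping class group on character varieties.} \texttt{arXiv:2203.10946}.

\bibitem[MT]{MT} G. Massuyeau, V. Turaev, \emph{Quasi-Poisson structures on representation spaces of surfaces.} Int. Math. Res. Not. (2014), no. 1, 1--64.

\bibitem[PX]{PX} D. Pickrell, E. Z. Xia, \emph{Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces.} Comment. Math. Helv. 77 (2002), 339--362.

\bibitem[PrX]{PrX} J. P. Previte, E. Z. Xia, \emph{Topological dynamics on moduli spaces II.} Trans. Amer. Math. Soc. 354 (2002), 2475--2494.

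\bibitem[RR]{RR} J. Rebelo, R. Roeder, \emph{Dynamics of groups of automorphisms of character varieties and Fatou/Julia decomposition for Painlev\'e 6.} Indiana Univ. Math. J. 73 (2024).

\end{thebibliography}
\end{document}
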